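\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\let\pa\partial
\let\eps\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\DD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Fluid-driven fracture with Griffith's criterion]{Global weak solutions of the fluid-driven fracture problem with Griffith's criterion and their sixth-order thin-film limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

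\begin{abstract}
We study a thin film of viscous fluid which detaches an elastic layer from its base, in plane strain. The film obeys the Reynolds equation with the no-slip mobility, the layer obeys linear elasticity, and the two crack tips advance irreversibly according to Griffith's criterion. For an infinitely thick layer this is the classical KGD model of hydraulic fracture. For every positive toughness and all initial openings of finite energy we construct global weak solutions. We prove that their tips move continuously, that they move only at the critical stress intensity, and that the energy balance holds with equality. The main tool is a H\"older estimate for the opening in terms of the degenerate viscous dissipation, valid up to the tips. We also justify two reduced models: the nonlinear sixth-order thin-film equation for thin layers, and the explicit $t^{2/3}$ propagation law for slow injection.
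\end{abstract}

\maketitle

\section{Introduction}

A viscous fluid forced beneath an elastic layer lifts the layer and spreads by breaking its bond with the base. Magma intrusions grow in this way, and the same mechanism is exploited in hydraulic fracturing \cite{Det16,HBB15}. These are fluid--structure interaction (FSI) problems with a thin fluid domain, and in applications they are described by reduced models built on the Reynolds equation.

When the structure is also thin, the usual reduced model is a sixth-order thin-film equation. Bukal and Muha \cite{BM19} derived its linear version from a linear 3D/3D FSI problem, as a step towards more realistic nonlinear problems. In \cite{BM22} they obtained the nonlinear equation from a 2D/1D problem in which the structure stays away from the base. The applications above, however, involve a \emph{front} at which the film thickness vanishes, and the main unknown is the position of this front. Local analysis shows that the sixth-order equation with no slip does not allow such a front to advance \cite{FK04,HBB15}. Close to the front the structure cannot be treated as a plate. Lister, Skinner and Large \cite{LSL19} kept the full equations of elasticity and fracture, and computed advancing travelling waves. For an infinitely thick structure this description is the KGD model, which goes back to Khristianovic and Zheltov \cite{KZ55}, Geertsma and de Klerk \cite{GdK69}, and Spence and Sharp \cite{SS85}.

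The resulting free boundary problem couples a degenerate nonlocal parabolic equation of third order with a rate-independent law for the tips. Its analysis was started by Imbert and Mellet \cite{IM11}, who constructed weak solutions for zero toughness, where no free boundary condition is imposed. For the physical cubic mobility their initial data must be positive almost everywhere. The zero-toughness theory has since been extended in several directions, including finite speed of propagation, see \cite{DLST24,ST26} and the references therein. The problem with positive toughness was formulated in \cite{IM11} and left open. To the best of our knowledge, the only propagating solutions constructed so far are the self-similar ones of \cite{IM15}. Griffith's criterion for fluid-driven cracks has been treated for a fluid at uniform pressure \cite{ADT14}. The analogous problem for capillary films is that of a prescribed nonzero contact angle. Global weak solutions were obtained there by Otto \cite{Ott98} for linear mobility, and in \cite{BGK05,Mel15} for other mobilities with a relaxed form of the boundary condition.

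In this paper we solve the existence problem for positive toughness, cubic mobility and large data, for a layer of any thickness. Our contributions are the following. First, we show that the viscous dissipation controls the shape of the opening up to the tips, although its weight degenerates and the pressure is nonlocal. This estimate takes the place of the inequalities of Bernis \cite{Ber96} for capillary films. It is proved by blow-up, in the manner of \cite{Sim97,RS16}, from a Liouville theorem for families of uniformly pressurized cracks. Second, we construct solutions by incremental minimization, as in variational fracture mechanics \cite{FM98}, together with De Giorgi's interpolation \cite{AGS08}. Third, we show that for \emph{every} weak solution the flux of energy to small scales is concentrated at the tips and equals the energy release rate. We use a mollified energy, as in \cite{CET94}, with an exponential kernel which turns the contribution of a tip into an exact differential. This yields the propagation law and the energy equality. Finally, we justify two reduced models.

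\subsection{Problem formulation}
An isotropic elastic layer $\R\times(0,H)$, $0<H\le\infty$, is in plane strain. Its top is free and its bottom carries no shear stress. Outside the crack $(a(t),b(t))$ the bottom has zero normal displacement. Equivalently, the crack lies in the midplane of a slab of thickness $2H$. Solving the Lam\'e system by the Fourier transform shows that, in non-dimensional units, the opening $w$ and the normal load $p$ are related by $p=Lw$, where $L$ has the symbol
\begin{equation}\label{eq:symbol}
\sigma_H(\xi)=|\xi|\,\frac{\sinh^2(H|\xi|)-H^2\xi^2}{\sinh(H|\xi|)\cosh(H|\xi|)+H|\xi|}\,,\qquad \sigma_\infty(\xi)=|\xi|\,.
\end{equation}
We take \eqref{eq:symbol} as the definition of $L$. The unknowns $w\ge0$, $a$ and $b$ satisfy
\begin{align}
\pa_tw&=\pa_x(w^3\pa_xp)+S\,,\quad p=Lw&&\text{in }(a(t),b(t))\,,\label{eq:reynolds}\\
w&=0\ \text{ outside }(a(t),b(t))\,,&& w^3\pa_xp=0\ \text{ at }a(t),\,b(t)\,,\label{eq:bc}
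\end{align}
where $S$ describes injection of fluid. The \emph{stress intensity factors} are
\[
K_a=\lim_{x\downarrow a}\frac{w(x)}{\sqrt{x-a}}\,,\qquad K_b=\lim_{x\uparrow b}\frac{w(x)}{\sqrt{b-x}}\,.
\]
Given the toughness $K_c$, the tips move according to Griffith's criterion
\begin{equation}\label{eq:griffith}
a'\le0\le b'\,,\qquad K_a,K_b\le K_c\,,\qquad (K_c-K_a)\,a'=(K_c-K_b)\,b'=0\,.
\end{equation}
The elastic energy, the viscous dissipation and the fracture energy per unit length are
\[
E(w)=\frac12\langle Lw,w\rangle\,,\qquad D(w)=\int_{\{w>0\}}w^3|\pa_xLw|^2\dd x\,,\qquad G_c=\frac\pi8K_c^2\,.
\]
We write $\ell=b-a$ for the length of the crack.

\smallskip
\noindent{\em Assumptions on data.}
\begin{enumerate}
\item[(A1)] $K_c>0$, $a_0<b_0$, and $w_0\in H^{1/2}(\R)$ is nonnegative, not identically zero, and supported in $[a_0,b_0]$.
\item[(A2)] $S\in L^\infty_{\rm loc}([0,\infty);H^{1/2}(\R))$ is nonnegative and supported in $[a_0,b_0]$.
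\end{enumerate}

\begin{remark}
Assumption (A1) asks only for finite energy. The initial opening may vanish on parts of the crack, and it need not have subcritical, or even finite, stress intensity factors.
\end{remark}

\subsection{Main results}
All our results rest on the following estimate. If $s$ is the explicit profile \eqref{eq:s}, which carries the square-root singularities of $w$ at the two tips, then
\begin{equation}\label{intro:key}
[w-s]_{C^{3/5}(\R)}^5\le C\big(1+D(w)\big)\,.
\end{equation}
No positive lower bound on $w$ is required. The precise statement, with two refinements, is Proposition \ref{prop:holder}. Since $3/5>1/2$, estimate \eqref{intro:key} makes the stress intensity factors continuous along sequences with bounded dissipation.

\begin{theorem}\label{tm:exist}
Let $0<H\le\infty$ and assume (A1)--(A2). Then problem \eqref{eq:reynolds}--\eqref{eq:griffith} with initial data $(w_0,a_0,b_0)$ has a global weak solution in the sense of Definition \ref{def:weak}. In particular, for a.e.~$t>0$,
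\[
w(x,t)=K_b(t)\sqrt{b(t)-x}+O\big((b(t)-x)^{3/5}\big)\quad\text{as }x\uparrow b(t)\,,\qquad K_b(t)\le K_c\,,
\]
and the same holds at $a(t)$.
\end{theorem}

In Definition \ref{def:weak} the last condition in \eqref{eq:griffith} is replaced by an energy inequality. Our second main result recovers that condition. For $\eps>0$ we introduce the averaged stress intensity factors
\begin{equation}\label{eq:Keps}
K_a^\eps=\frac{2}{\sqrt\pi\,\eps^{3/2}}\int w\,e^{(a-x)/\eps}\dd x\,,\qquad
K_b^\eps=\frac{2}{\sqrt\pi\,\eps^{3/2}}\int w\,e^{(x-b)/\eps}\dd x\,.
\end{equation}
They are defined at every time, and they converge to $K_a$ and $K_b$ whenever these exist.

\begin{theorem}\label{tm:griffith}
Assume (A1)--(A2) and let $(w,a,b)$ be any weak solution. Then:
\begin{enumerate}[(a)]
\item the tips $a$ and $b$ are continuous on $[0,\infty)$, and $w\in C([0,\infty);H^{1/2}(\R))$;
\item for every $t\ge0$,
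\begin{equation}\label{eq:balance}
E(w(t))+G_c\big(\ell(t)-\ell(0)\big)+\int_0^tD(w)\dd t'=E(w_0)+\int_0^t\langle Lw,S\rangle\dd t'\,;
\end{equation}
\item criterion \eqref{eq:griffith} holds for a.e.~$t$. Moreover, for every $T>0$,
\begin{equation}\label{eq:griffith2}
\lim_{\eps\downarrow0}\left(\int_0^T|K_a^\eps-K_c|^2\,|\mathrm da|+\int_0^T|K_b^\eps-K_c|^2\dd b\right)=0\,.
\end{equation}
\end{enumerate}
\end{theorem}

The integrals in \eqref{eq:griffith2} are Stieltjes integrals. Hence all of the crack growth takes place at the critical stress intensity, including any growth on a null set of times. The third theorem identifies two reduced models.

\begin{theorem}\label{tm:limits}
Let $w_0$ be as in (A1), and let $S_0$ satisfy (A2) and be independent of time.
\begin{enumerate}[(a)]
\item (Thin layer.) Let $w_0,S_0\in H^2(\R)$ and $G>0$. For $H\le1$ let $w^H$ be a weak solution with $S=H^3S_0/6$ and $G_c=H^3G/6$. On a subsequence as $H\downarrow0$, the functions $w^H(x,6t/H^3)$ converge in $C([0,T];L^3(\R))$, for every $T$, to a nonnegative $u\in L^\infty_{\rm loc}([0,\infty);H^2(\R))$. The limit satisfies $u(0)=w_0$, $\one_{\{u>0\}}u^{3/2}\pa_x^5u\in L^2(\R\times(0,T))$ and
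\begin{equation}\label{eq:sixth}
\pa_tu=\pa_x\big(\one_{\{u>0\}}u^3\pa_x^5u\big)+S_0
\end{equation}
in the sense of distributions on $\R\times(0,\infty)$. Furthermore, $\supp u(t)\subset[a_0,b_0]$ for all $t$.
\item (Injection.) Let $H=\infty$, $Q=\int S_0>0$ and $M_0=\int w_0$. For $\nu>0$ let $\ell_\nu$ be the crack length of a weak solution with $S=\nu S_0$. Then $\ell_\nu(t)\to\infty$ as $t\to\infty$. If $w_0$ is a multiple of $\sqrt{((x-a_0)(b_0-x))_+}$ with stress intensity at most $K_c$, then, locally uniformly in $t\ge0$,
\begin{equation}\label{eq:law}
\lim_{\nu\downarrow0}\ell_\nu(t/\nu)=\max\bigg\{b_0-a_0,\ \Big(\frac{8(M_0+Qt)}{\pi K_c}\Big)^{2/3}\bigg\}\,.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
In (a) the limit is a weak solution of the type introduced in \cite{BF90}. Thus the sixth-order equation is the correct reduced model on the bending time scale, even in the presence of fronts. On that time scale no fluid leaves the initial crack, however strong the injection. Formula \eqref{eq:law} is the toughness-dominated law known from formal asymptotics \cite{Gar06,Det16}.
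\end{remark}

\begin{remark}
We take the Reynolds equation as given, and we treat only plane strain and distributed sources. We do not prove uniqueness, or absolute continuity of the tips. The faces of the crack are allowed to touch between the tips. By \eqref{intro:key}, for a.e.~$t$ there is no square-root singularity at such contact points.
\end{remark}

\section{Weak solutions and dissipation estimates}\label{sec:est}

\subsection{Notation and definitions}
Let $\Lambda=(-\pa_x^2)^{1/2}$ and write $L=\Lambda+\mathcal R$. The difference $\sigma_H(\xi)-|\xi|$ decays exponentially, and $\sigma_H(\xi)\sim H^3\xi^4/6$ as $H\xi\to0$. Therefore, with absolute constants,
\begin{equation}\label{eq:R}
\|\pa_x^j\mathcal Rw\|_{L^\infty}\le C_jH^{-2-j}\|w\|_{L^1}\,,\qquad \sigma_H(\xi)\asymp\min\{|\xi|,H^3\xi^4\}\,.
\end{equation}
Negative powers of $H$ are zero if $H=\infty$. In particular, $E(w)$ and $\|w\|_{L^1}$ control $\|w\|_{H^{1/2}}$. We write $B_r(x)=[x-r,x+r]$, and $[v]_I$ denotes the H\"older seminorm of $v$ on $I$ \emph{with exponent $3/5$}. Given $a<b$ and $K_a,K_b\in\R$, let
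\begin{equation}\label{eq:s}
s(x)=\frac{K_a(b-x)+K_b(x-a)}{(b-a)^{3/2}}\,\sqrt{\big((x-a)(b-x)\big)_+}\,.
\end{equation}

\begin{definition}\label{def:adm}
A triple $(w,a,b)$ is \emph{admissible} if $w\ge0$ is supported in $[a,b]$,
\[
w=s+v\quad\text{with}\quad K_a,K_b\in[0,K_c]\quad\text{and}\quad[v]_\R<\infty\,,
\]
the distribution $Lw$ belongs to $H^1_{\rm loc}(\{w>0\})$, and $D(w)<\infty$. We then set
\[
Z(w)=\one_{\{w>0\}}w^{3/2}\pa_xLw\,,\qquad\text{so that}\qquad D(w)=\|Z(w)\|_{L^2}^2\,.
\]
\end{definition}

The numbers $K_a$ and $K_b$ in this definition are the stress intensity factors of $w$.

\begin{definition}\label{def:weak}
A \emph{weak solution} of \eqref{eq:reynolds}--\eqref{eq:griffith} is a triple $(w,a,b)$, defined for $t\ge0$ and equal to $(w_0,a_0,b_0)$ at $t=0$, such that:
\begin{enumerate}[(i)]
\item $w\in C([0,\infty);L^3(\R))\cap L^\infty_{\rm loc}([0,\infty);H^{1/2}(\R))$, the real-valued functions $-a$ and $b$ are nondecreasing, and $\supp w(t)\subset[a(t),b(t)]$ for all $t$;
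\item $(w(t),a(t),b(t))$ is admissible for a.e.~$t$, and $D(w)\in L^1_{\rm loc}([0,\infty))$;
\item with $J=-w^{3/2}Z(w)$, we have $\pa_tw+\pa_xJ=S$ in the sense of distributions on $\R\times(0,\infty)$;
\item \eqref{eq:balance} holds with ``$\le$'' in place of ``$=$'' for every $t\ge0$.
\end{enumerate}
\end{definition}

The field $Z(w)$ is jointly measurable, because it is an a.e.~limit of the same expression with $Lw$ mollified in $x$. The no-flux condition is contained in (iii).

In the rest of this section $(w,a,b)$ is admissible. Constants depend only on an upper bound for
\begin{equation}\label{eq:class}
K_c+(b-a)+(b-a)^{-1}+\|w\|_{H^{1/2}}\,,
\end{equation}
and we put $\DD=1+H^{-6}+D(w)$. Directly from \eqref{eq:s}, on $(a,b)$ we have
\begin{equation}\label{eq:sprop}
|s'|\le\frac{2s}{\dist(x,\{a,b\})}\,,\qquad \big|s-K_a\sqrt{x-a}\big|\le C(x-a)\,,\qquad \big|s-K_b\sqrt{b-x}\big|\le C(b-x)\,,
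\end{equation}
and $s-K_a\sqrt{x-a}-K_b\sqrt{b-x}$ is Lipschitz with constant $C$. By \eqref{eq:explicit}, $\Lambda s$ is affine on $(a,b)$ with bounded slope. Together with \eqref{eq:R} this gives
\begin{equation}\label{eq:mu}
\mu(\R)\le C\DD\,,\qquad\text{where}\quad \mathrm d\mu=z^2\dd x\,,\quad z=\one_{\{w>0\}}w^{3/2}\pa_x\Lambda v\,.
\end{equation}

\subsection{A lower bound for the local dissipation}
The next lemma states that an oscillation of $v$ which is extremal among all scales costs dissipation.

\begin{lemma}\label{lem:local}
There exists $\eta\in(0,1)$ with the following property. Let $x_0\in[a,b]$, $h>0$ and $0<r\le\eta\min\{1,h\}$. Assume that
\begin{equation}\label{eq:extremal}
\max_\pm|v(x_0\pm r)-v(x_0)|\ge\frac h2\,,\qquad [v]_{B_{\lambda r}(x_0)}\le\frac{h}{r^{3/5}}(1+2\lambda)^{3/10}\quad\text{for all }\lambda>0\,.
\end{equation}
Then
\[
\mu\big(B_{r/\eta}(x_0)\big)\ge\eta\Big(h+\max_{B_r(x_0)}w\Big)^3\,\frac{h^2}{r^3}\,.
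\]
\end{lemma}

\begin{proof}
Suppose that the claim fails for $\eta=1/n$, for data indexed by $n$ and centres $x_n$. By reflection we may assume that $a_n$ is the tip nearest to $x_n$. Let $W_n$, $V_n$, $\Sigma_n$ be the functions $w_n$, $v_n$, $s_n$ evaluated at $x_n+r_nx$ and divided by $h_n$. Put $d_n=(x_n-a_n)/r_n$ and $m_n=1+\max_{[-1,1]}W_n$. Then
\begin{equation}\label{eq:blow}
\int_{(-n,n)\cap\{W_n>0\}}(W_n/m_n)^3\,|\pa_x\Lambda V_n|^2\dd x\to0\,.
\end{equation}
We pass to subsequences without mention. By \eqref{eq:extremal}, $V_n-V_n(0)$ converges locally uniformly to a \emph{nonconstant} function $V\in C^{3/5}_{\rm loc}(\R)$, and all these functions are bounded by $C(1+|x|)^{9/10}$. Hence $\pa_x\Lambda V_n\to\pa_x\Lambda V$ as distributions. By \eqref{eq:blow}, $\pa_x\Lambda V=0$ on every open set on which $W_n/m_n$ converges locally uniformly to a positive function. We show that one of the cases of Lemma \ref{lem:liouville} applies, which is a contradiction.

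Assume first that $d_n\to\infty$. Since $V_n(-d_n)=0$, we have $|V_n(0)|\le Cd_n^{9/10}$. By \eqref{eq:sprop}, $\Sigma_n(x)=\Sigma_n(0)(1+O(1/d_n))$ on compact sets. If $\Sigma_n(0)\ge cd_n$, then $W_n/\Sigma_n(0)\to1$ and $W_n/m_n\to1$, so case (a) applies. If $\Sigma_n(0)/d_n\to0$, then $W_n-W_n(0)\to V$. In that event either $W_n(0)\to\infty$ and case (a) applies again, or $W_n\to V+\mathrm{const}\ge0$ and case (c) applies.

Assume now that $d_n$ converges. We translate the limit tip to the origin and add a constant to $V$, so that $V_n\to V$ and $V=0$ on $(-\infty,0]$. Since $r_n\to0$ and $r_n/h_n\to0$, \eqref{eq:sprop} gives $\Sigma_n=\kappa_n\sqrt{(x+o(1))_+}+o(1)$ on compact sets, with $\kappa_n\ge0$. If $\kappa_n\to\infty$, then $W_n/m_n\to c\sqrt{x_+}$ with $c>0$, and case (b) applies. If $\kappa_n\to\kappa$, then $W_n\to V+\kappa\sqrt{x_+}\ge0$, and case (c) or (d) applies.
\end{proof}

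\subsection{H\"older estimates and compactness}
For $0<\eps\le1$ let
\[
A_\eps(x)=\sup_{R\ge\eps}R^{-3/10}[v]_{B_R(x)}\,.
\]

\begin{proposition}\label{prop:holder}
For all $0<\eps\le1$ and $R>0$,
\begin{align}
[v]_\R^5&\le C\DD\,,\label{eq:H1}\\
\int_a^bA_\eps(x)^5\dd x&\le C\eps^{-1/2}\DD\,,\label{eq:H2}\\
K_a^3[v]_{B_R(a)}^2+K_b^3[v]_{B_R(b)}^2&\le CR^{3/10}\DD\,.\label{eq:H3}
\end{align}
\end{proposition}

\begin{proof}
Fix $x\in\R$ and $\gamma\in\{3/10,3/20\}$, and let $A=\sup_{R\ge\eps}R^{-\gamma}[v]_{B_R(x)}$. This number is finite, and we may assume that it is positive. Choose $R\ge\eps$ and $x_0,x_1\in B_R(x)$ such that
\[
|v(x_0)-v(x_1)|\ge h/2\,,\qquad\text{where}\quad r=|x_0-x_1|>0\,,\quad h=AR^\gamma r^{3/5}\,.
\]
One of the two points, say $x_0$, lies in $[a,b]$. Since $r\le2R$, we have $B_{\lambda r}(x_0)\subset B_{(1+2\lambda)R}(x)$, and therefore \eqref{eq:extremal} holds. It follows that $|v|\ge h/8$ on an interval of length $cr$, so $hr\le C\|v\|_{L^1}\le C$. Moreover, $h\ge cAr^{3/5+\gamma}$. Hence there is a constant $A_0$ such that $A\ge A_0$ implies $r\le\eta\min\{1,h\}$. In that case Lemma \ref{lem:local} gives
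\begin{equation}\label{eq:applied}
\mu\big(B_{3R/\eta}(x)\big)\ge\eta\Big(h+\max_{B_r(x_0)}w\Big)^3h^2r^{-3}\,.
\end{equation}

Take $\gamma=3/10$. The right hand side of \eqref{eq:applied} is at least $\eta A^5R^{3/2}$, and thus
\[
A_\eps(x)^5\le C+C\sum_{j\ge0}(2^j\eps)^{-3/2}\mu\big(B_{2^j\eps}(x)\big)\,.
\]
For $\eps=1$ and $x=a$ this gives \eqref{eq:H1}, by \eqref{eq:mu}. Since $\int\mu(B_R(x))\dd x=2R\mu(\R)$, integration gives \eqref{eq:H2}.

Now take $\gamma=3/20$ and $x=b$. As $\eps$ is arbitrary, for \eqref{eq:H3} it suffices to prove $K_b^3A^2\le C\DD$. We may assume $K_b>0$ and $A\ge A_0$. Let $R_*=cK_b^{10}\DD^{-2}$. If $c$ is small, then \eqref{eq:sprop} and \eqref{eq:H1} give
\[
w(y)\ge\tfrac12K_b\sqrt{b-y}\qquad\text{for }0\le b-y\le3R_*\,.
\]
If $R\ge R_*$, then $A\le2R_*^{-3/20}[v]_\R\le C\DD^{1/2}K_b^{-3/2}$. If $R<R_*$, then $w(x_0-r)\ge K_b\sqrt r/2$, and \eqref{eq:applied} yields $C\DD\ge K_b^3A^2(R/r)^{3/10}\ge cK_b^3A^2$. The tip $a$ is symmetric.
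\end{proof}

\begin{corollary}\label{cor:compact}
Fix $H$ and $K_c$. Let $(w_n,a_n,b_n)$ be admissible, with \eqref{eq:class} and $D(w_n)$ bounded. Then a subsequence converges to an admissible triple $(w,a,b)$. The openings converge uniformly and in $H^{1/2}$, the stress intensity factors converge, and $Z(w_n)\rightharpoonup Z(w)$ in $L^2(\{w>0\})$. In particular, $D(w)\le\liminf D(w_n)$ along this subsequence.
\end{corollary}

\begin{proof}
On a subsequence the tips and the stress intensity factors converge, and so does $s_n$, uniformly and in $H^{1/2}$. By \eqref{eq:H1} we may assume the same of $v_n$, with a limit in $C^{3/5}$. On compact subsets of $\{w>0\}$ the functions $w_n$ are eventually bounded below. There $\pa_xLw_n$ is bounded in $L^2$ and converges to $\pa_xLw$ as a distribution.
\end{proof}

\subsection{The mollified pressure}
Let $\rho_\eps(x)=e^{-|x|/\eps}/(2\eps)$. With this kernel, the stress ahead of a tip contributes a pure exponential to $\rho_\eps*Lw$ inside the crack. We subtract these contributions and define, on $(a,b)$,
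\begin{equation}\label{eq:Y}
Y_\eps=\pa_x(\rho_\eps*Lw)+\frac{\sqrt\pi}{4\eps^{3/2}}\Big(K_b^\eps e^{(x-b)/\eps}-K_a^\eps e^{(a-x)/\eps}\Big)\,.
\end{equation}

\begin{proposition}\label{prop:moll}
For $0<\eps\le1$ we have $|K_b^\eps-K_b|\le C\DD^{1/5}\eps^{1/10}$ and
\begin{equation}\label{eq:M1}
|K_b^\eps-K_b|^2\,\eps^{-3}\int w^3e^{(x-b)/\eps}\dd x\le C\DD\,,
\end{equation}
and likewise at $a$. Furthermore,
\begin{equation}\label{eq:M2}
\int_a^bw^3Y_\eps^2\dd x\le C\DD\,,\qquad w^{3/2}Y_\eps\rightharpoonup Z(w)\quad\text{in }L^2(a,b)\text{ as }\eps\downarrow0\,.
\end{equation}
\end{proposition}

\begin{proof}
The normalization in \eqref{eq:Keps} is exact for the profile $\sqrt{b-x}$. Hence \eqref{eq:sprop}, \eqref{eq:H1} and \eqref{eq:H3} give
\begin{gather*}
|K_b^\eps-K_b|^2\le C\DD^{2/5}\eps^{1/5}\,,\qquad K_b^3|K_b^\eps-K_b|^2\le C\DD\eps^{1/2}\,,\\
\eps^{-3}\int w^3e^{(x-b)/\eps}\dd x\le C\big(K_b^3\eps^{-1/2}+\DD^{3/5}\eps^{-1/5}\big)\,.
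\end{gather*}
This proves \eqref{eq:M1}.

By \eqref{eq:explicit}, $\Lambda s$ is the sum of an affine function and a function which vanishes on $(a,b)$. At distance $y$ ahead of the tip $b$ the latter equals $-K_b/(2\sqrt y)+O(\sqrt y+y)$. For $x\in(a,b)$, this half-line therefore contributes
\[
\Big(-\frac{\sqrt\pi}{4}K_b\,\eps^{-3/2}+O(\eps^{-1/2})\Big)e^{(x-b)/\eps}
\]
to $\pa_x(\rho_\eps*\Lambda s)$. The tip $a$ is symmetric. By \eqref{eq:R}, \eqref{eq:M1} and $\|w\|_{L^\infty}\le C\DD^{1/5}$, the bound in \eqref{eq:M2} reduces to
\begin{equation}\label{eq:M3}
\int w^3y_\eps^2\dd x\le C\DD\,,\qquad y_\eps=\rho_\eps*\pa_x\Lambda v\,.
\end{equation}

Fix $x$ with $w(x)>0$ and put $h(x)=\eps^{9/10}A_\eps(x)$. Then
\begin{equation}\label{eq:point}
|v(x+\eps\zeta)-v(x)|\le h(x)\max\{|\zeta|^{3/5},|\zeta|^{9/10}\}\,,\qquad\zeta\in\R\,.
\end{equation}
Since $\rho_1''=\rho_1-\delta_0$, the kernel $\pa_x\Lambda\rho_1$ is the Hilbert transform of $\rho_1$ minus $\mathrm{p.v.}\,1/(\pi\zeta)$. It is odd and bounded by $C|\zeta|^{-1}(1+|\zeta|)^{-2}$. Thus $|y_\eps(x)|\le Ch(x)\eps^{-2}$.

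Let $r$ be the distance from $x$ to $\{w\le w(x)/2\}$. If $r\ge\eps$, split $\rho_\eps$ with a standard cutoff which equals one on $B_{r/2}(0)$ and is supported in $B_r(0)$. The inner part contributes at most $Cw(x)^{-3/2}(\rho_\eps*|z|)(x)$ to $|y_\eps(x)|$. After rescaling by $\eps$, the outer part is a Schwartz function with seminorms $O(e^{-r/(4\eps)})$. Its image under $\pa_x\Lambda$ has zero mean and is bounded by $Ce^{-r/(4\eps)}(1+|\zeta|)^{-3}$. Using \eqref{eq:point}, we find for every value of $r$ that
\[
w(x)^{3/2}|y_\eps(x)|\le C(\rho_\eps*|z|)(x)+Cw(x)^{3/2}e^{-r/(4\eps)}h(x)\eps^{-2}\,.
\]
At some point $x'\in(a,b)$ with $|x'-x|=r$ we have $w(x')=w(x)/2$. Consequently,
\begin{gather*}
w(x)\le2|v(x')-v(x)|+2|s(x')-s(x)|\le C(1+r/\eps)\big(h(x)+h_s(x)\big)\,,\\
h_s(x)=\eps\Big(1+\frac{K_a}{\sqrt{\eps+x-a}}+\frac{K_b}{\sqrt{\eps+b-x}}\Big)\,.
\end{gather*}
Combining the last two estimates, we obtain
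\[
\int w^3y_\eps^2\dd x\le C\mu(\R)+C\eps^{-4}\int_a^b\big(h^5+h_s^3h^2\big)\dd x\,.
\]
The term with $h^5$ is at most $C\DD$ by \eqref{eq:H2}. By \eqref{eq:H1} and \eqref{eq:H3},
\[
h^2\le C\DD^{2/5}\eps^{6/5}\,,\qquad K_b^3h(x)^2\le C\DD\eps^{6/5}(\eps+b-x)^{3/10}\,,
\]
and similarly at $a$. The term with $h_s^3h^2$ is therefore at most
\[
C\DD^{2/5}\eps^{1/5}+C\DD\eps^{1/5}\int_0^\infty(\eps+y)^{-6/5}\dd y\le C\DD\,.
\]
This proves \eqref{eq:M3}. Finally, $Y_\eps\to\pa_xLw$ as distributions on $(a,b)$. On compact subsets of $\{w>0\}$ the family is bounded in $L^2$, so it converges weakly there. Together with the uniform bound, this gives the convergence in \eqref{eq:M2}.
\end{proof}

\section{Construction of weak solutions --- proof of Theorem \ref{tm:exist}}\label{sec:exist}

We discretize in time and minimize over the opening and the tips together. In each step the mobility is frozen and nondegenerate, and $w\ge0$ is imposed as a constraint. Constants may now depend on the data, on $H$ and on a time horizon $T$.

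\subsection{The incremental problem}
Let $0<\delta\le1$, $\tau=\delta^5$, and let $\vartheta$ be a standard mollifier at scale $\delta^2$. Let $S^k$ be the mean of $S$ over $((k-1)\tau,k\tau)$. We start from $(w^0,a^0,b^0)=(w_0,a_0,b_0)$. In step $k$ we put
\[
\bar w=w^{k-1}+\tau S^k\,,\qquad m=(\vartheta*w^{k-1})^3+\delta\,.
\]
For $0<\theta\le\tau$ we minimize
\begin{equation}\label{eq:incr}
E(w)+G_c(b-a)+\frac\theta2\,\mathsf D\,,\qquad\text{where}\quad\mathsf D=\int\frac{J^2}{m}\dd x\,,\quad J(x)=\frac1\theta\int_{-\infty}^x(\bar w-w)\,.
\end{equation}
The competitors are $a\le a^{k-1}$, $b\ge b^{k-1}$, and nonnegative $w\in H^{1/2}(\R)$ supported in $[a,b]$ with $\int w=\int\bar w$. A minimizer exists by the direct method. We choose one for each $\theta$ and write $\mathsf D^k_\theta$ for its value of $\mathsf D$. The choice for $\theta=\tau$ defines $(w^k,a^k,b^k)$.

The minimal value is at most $E(\bar w)+G_c\ell^{k-1}$. It is an infimum of affine functions of $1/\theta$. Hence it is locally Lipschitz in $\theta$, with derivative $-\mathsf D^k_\theta/2$ a.e. Integration gives De Giorgi's inequality
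\begin{equation}\label{eq:DG}
E(w^k)+G_c\ell^k+\frac\tau2\mathsf D^k_\tau+\frac12\int_0^\tau\mathsf D^k_\theta\dd\theta\le E(w^{k-1})+G_c\ell^{k-1}+\tau\langle Lw^{k-1},S^k\rangle+\tau^2E(S^k)\,.
\end{equation}
In one step $(E+G_c\ell)^{1/2}$ increases by at most $\tau E(S^k)^{1/2}$. Therefore, for $k\tau\le T$, the quantity \eqref{eq:class} is bounded for all minimizers, uniformly in $\delta$ and $\theta$. Their masses are at least $\int w_0>0$, and $\|J\|_{L^1}\le C\mathsf D^{1/2}$.

\begin{lemma}\label{lem:min}
Every minimizer $(w,a,b)$ of \eqref{eq:incr} is admissible, and $J=-m\,\pa_xLw$ on $\{w>0\}$. If $\mathsf D\le N$, then
\begin{equation}\label{eq:mob}
\|w-\vartheta*w^{k-1}\|_{L^\infty}\le C_N\delta^{1/2}\,,\qquad D(w)\le(1+C_N\delta^{1/6})\,\mathsf D\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Regularity.} Define $q$ by $q'=-J/m$ and $\langle Lw-q,w\rangle=0$. Then
\[
\|q\|_{L^\infty}\le C\big(1+(\mathsf D/\delta)^{1/2}\big)\,.
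\]
The first variation of $\theta\mathsf D/2$ in a direction $\psi$ of zero mean is $-\int q\psi$. For $\psi\ge0$ supported in $[a,b]$ we may vary $w$ in the direction $\psi-w\int\psi/\int w$, and we obtain $\langle Lw-q,\psi\rangle\ge0$. Thus, with $f=q-\mathcal Rw$, the function $w$ minimizes
\[
u\mapsto\frac12\langle\Lambda u,u\rangle-\int fu_+\dd x
\]
among nonnegative $u$ supported in $[a,b]$. Replacing $u$ by $u_+$ does not increase this functional, so the sign constraint can be dropped. Comparing $w$ with $w+\lambda\psi$ and letting $\lambda\to0$, we find $|\langle\Lambda w,\psi\rangle|\le\|f\|_{L^\infty}\|\psi\|_{L^1}$. Hence $\Lambda w\in L^\infty(a,b)$, and Lemma \ref{lem:airfoil} gives
\begin{equation}\label{eq:crude}
w=s+v\,,\qquad|K_a|+|K_b|+\|v\|_{W^{1,5/2}(\R)}\le C\big(1+(\mathsf D/\delta)^{1/2}\big)\,.
\end{equation}
In particular $v\in C^{3/5}$, and $K_a,K_b\ge0$ because $w\ge0$. The nonnegative function $Lw-q$ on $(a,b)$ is orthogonal to $w$, so $Lw=q$ on $\{w>0\}$. This gives the formula for $J$, and $D(w)<\infty$.

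\emph{Stability of the tips.} Suppose that $K=K_b>0$. Choose $\alpha\in(a,b)$ such that $w>0$ on $[\alpha,b)$, and let
\[
\varphi(x)=(b-\alpha)^{-3/2}(x-\alpha)_+^{3/2}(b-x)_+^{1/2}\,,\qquad\varphi_\lambda=\varphi(\cdot-\lambda)\,.
\]
For small $\lambda>0$ the function $w_\lambda=w+K(\varphi_\lambda-\varphi)$ is nonnegative. Indeed, $\varphi$ is nonincreasing near $b$, and $w$ is bounded below on the rest of $[\alpha,b]$. So $(w_\lambda,a,b+\lambda)$ is a competitor. Since $E(\varphi_\lambda)=E(\varphi)$,
\[
E(w_\lambda)-E(w)=K\langle L(w-K\varphi),\varphi_\lambda-\varphi\rangle\,.
\]
By \eqref{eq:crude}, $L(w-K\varphi)\in L^{5/2}$ in a neighbourhood of $[\alpha,b]$, while $(\varphi_\lambda-\varphi)/\lambda\to-\varphi'$ in $L^{5/3}$. Moreover, $\int\varphi'\mathcal R\varphi=0$, and \eqref{eq:explicit} gives $\int_\alpha^b\varphi'\Lambda\varphi=-\pi/8$. Therefore
\[
\lim_{\lambda\downarrow0}\frac{E(w_\lambda)-E(w)}{\lambda}=-K\int q\varphi'\dd x-\frac\pi8K^2\,.
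\]
The derivative of $\theta\mathsf D/2$ is $K\int q\varphi'$. Minimality gives $G_c-\pi K^2/8\ge0$, that is, $K_b\le K_c$. The tip $a$ is symmetric.

\emph{The mobility.} Let $\mathsf D\le N$. By \eqref{eq:crude}, $\|w\|_{C^{1/2}}\le C_N\delta^{-1/2}$, so $|w-\vartheta*w|\le C_N\delta^{1/2}$. Since $w-w^{k-1}=\tau S^k-\theta J'$, we also have $|\vartheta*(w-w^{k-1})|\le C_N\tau\delta^{-4}=C_N\delta$. This proves the first bound in \eqref{eq:mob}. It implies $w\le(1+C_N\delta^{1/6})m^{1/3}$, which gives the second.
\end{proof}

\subsection{Passage to the limit}\label{sec:limit}
For $t=(k-1)\tau+\theta$ with $0<\theta\le\tau$, let $w_\tau$, $a_\tau$, $b_\tau$, $J_\tau$, $m_\tau$, $\mathsf D_\tau$ denote the quantities of the full $k$-th step. Let $\tilde w_\tau$ and $\tilde{\mathsf D}_\tau$ denote those of the minimizer with parameter $\theta$. At $t=0$ we use the initial data. By \eqref{eq:DG}, $\mathsf D_\tau$ and $\tilde{\mathsf D}_\tau$ are bounded in $L^1(0,T)$. The relation $w^k-w^{k-1}=\tau(S^k-\pa_xJ_\tau)$ and the bound $\theta\mathsf D^k_\theta\le C$ give
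\[
\|w_\tau(t)-w_\tau(t')\|_{H^{-2}}\le C(|t-t'|+\tau)^{1/2}\,,\qquad\|\tilde w_\tau(t)-w_\tau(t)\|_{H^{-2}}\le C\tau^{1/2}\,.
\]
The openings are bounded in $H^{1/2}$ and have bounded supports. By the theorems of Arzel\`a--Ascoli and Helly, there is a sequence $\tau\downarrow0$ along which $w_\tau$ and $\tilde w_\tau$ converge to the same limit $w$ in $L^3$, locally uniformly in time, and the tips converge at every time. The limit $(w,a,b)$ has the prescribed initial data and satisfies (i) of Definition \ref{def:weak}.

By Fatou's lemma, $\liminf\mathsf D_\tau(t)$ and $\liminf\tilde{\mathsf D}_\tau(t)$ are finite for a.e.~$t$. At such a time, Lemma \ref{lem:min} and Corollary \ref{cor:compact} show that $(w(t),a(t),b(t))$ is admissible and that
\[
D(w(t))\le\liminf\mathsf D_\tau(t)\,,\qquad D(w(t))\le\liminf\tilde{\mathsf D}_\tau(t)\,.
\]
This proves (ii). We now sum \eqref{eq:DG} over $k$. The work of the source converges by weak convergence in $H^{1/2}$ at each time and dominated convergence. Lower semicontinuity of $E$ and Fatou's lemma then give (iv).

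It remains to identify the flux. The functions $Z_\tau=-J_\tau/\sqrt{m_\tau}$ satisfy $\|Z_\tau(t)\|_{L^2}^2=\mathsf D_\tau(t)$. Fix $t$. By Lemma \ref{lem:min} and Corollary \ref{cor:compact}, along every subsequence on which $\mathsf D_\tau(t)$ is bounded,
\begin{equation}\label{eq:cond}
Z_\tau(t)\rightharpoonup Z(w(t))\quad\text{in }L^2(\{w(t)>0\})\,.
\end{equation}
Let $\psi\in L^2(\R\times(0,T))$ vanish on $\{w=0\}$, and put $g_\tau(t)=\int(Z_\tau-Z(w))\psi\dd x$. For every $N$, \eqref{eq:cond} and dominated convergence give $g_\tau\one_{\{\mathsf D_\tau\le N\}}\to0$ in $L^1(0,T)$. The set $\{\mathsf D_\tau>N\}$ has measure at most $C/N$. By the Cauchy--Schwarz inequality, its contribution to $\int|g_\tau|$ tends to zero as $N\to\infty$, uniformly in $\tau$. Hence $Z_\tau\rightharpoonup Z(w)$ in $L^2(\{w>0\})$. Since $\sqrt{m_\tau}\to w^{3/2}$ in $L^2_{\rm loc}$, we conclude that $J_\tau\to-w^{3/2}Z(w)$ as distributions. This gives (iii) and completes the proof of Theorem \ref{tm:exist}.

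\section{Energy balance and propagation law --- proof of Theorem \ref{tm:griffith}}\label{sec:griffith}

Let $(w,a,b)$ be a weak solution and fix $T>0$. The estimates of Section \ref{sec:est} hold for a.e.~$t\in(0,T)$ with a common constant, and $\DD\in L^1(0,T)$. Below, $o(1)$ refers to $\eps\downarrow0$.

\subsection{The mollified energy}
Let $E_\eps(w)=\frac12\langle\rho_\eps*Lw,w\rangle$. The operator $u\mapsto\pa_x(\rho_\eps*\Lambda u)$ is bounded on $L^3$, and $J\in L^2(0,T;L^{3/2})$. Since $E_\eps$ is quadratic and $w\in C([0,T];L^3)$, summing its increments over fine partitions of $[0,T]$ gives
\[
E_\eps(w(T))-E_\eps(w_0)=\int_0^T\!\!\int J\,\pa_x(\rho_\eps*Lw)\dd x\dd t+\int_0^T\langle\rho_\eps*Lw,S\rangle\dd t\,.
\]
By \eqref{eq:M2}, $\int JY_\eps\dd x\to-D(w)$ for a.e.~$t$, and these integrals are bounded by $C\DD$. We insert \eqref{eq:Y} and use dominated convergence to get
\begin{equation}\label{eq:flux}
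E(w_0)-E(w(T))+\int_0^T\big(\langle Lw,S\rangle-D(w)\big)\dd t=\frac\pi8\int_0^T\big(K_a^\eps F_a^\eps+K_b^\eps F_b^\eps\big)\dd t+o(1)\,,
\end{equation}
where
\[
F_a^\eps=-\frac{2}{\sqrt\pi\,\eps^{3/2}}\int Je^{(a-x)/\eps}\dd x\,,\qquad F_b^\eps=\frac{2}{\sqrt\pi\,\eps^{3/2}}\int Je^{(x-b)/\eps}\dd x\,.
\]

\subsection{The energy flux into a tip}
We do not yet know that $b$ is continuous. For $b_0<y<b(T)$ let $t_y=\inf\{t:b(t)\ge y\}$ be the arrival time of the tip. If $I$ is absolutely continuous and $\Psi$ is of class $C^1$, then
\begin{equation}\label{eq:graph}
\Psi(I(T),b(T))-\Psi(I(0),b_0)=\int_0^T\pa_1\Psi(I,b)\,I'\dd t+\int_{b_0}^{b(T)}\pa_2\Psi(I(t_y),y)\dd y\,.
\end{equation}
This is the chain rule along the graph of $b$, completed by vertical segments at the jumps and parametrized by $t+y$. We apply it with
\[
I(t)=\frac{2}{\sqrt\pi\,\eps^{3/2}}\int w(x,t)e^{x/\eps}\dd x\,,\qquad k_\eps(y)=I(t_y)e^{-y/\eps}\,.
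\]
Then $Ie^{-b/\eps}=K_b^\eps$. The equation for $w$ and the bound on $S$ in $L^4$ give
\[
\eps I'e^{-b/\eps}=F_b^\eps+\frac{2}{\sqrt{\pi\eps}}\int Se^{(x-b)/\eps}\dd x=F_b^\eps+O(\eps^{1/4})\,.
\]
Let $g(K)=K$ or $g(K)=(K-K_c)_+$, let $\Phi$ be the primitive of $g$ with $\Phi(0)=0$, and take $\Psi(I,y)=\eps\Phi(Ie^{-y/\eps})$. The left hand side of \eqref{eq:graph} tends to zero. Indeed, at every time $w$ belongs to $H^{1/2}(\R)$ and vanishes for $x>b$, so the Gagliardo seminorm controls $\int w^2/(b-x)$. Hence
\[
\eps(K_b^\eps)^2\le C\int\frac{w^2}{b-x}\,e^{(x-b)/\eps}\dd x\to0\,.
\]
Since also $K_b^\eps\le C\DD^{1/5}$, we obtain
\begin{equation}\label{eq:tip}
\int_0^Tg(K_b^\eps)F_b^\eps\dd t=\int_{b_0}^{b(T)}g(k_\eps)\,k_\eps\dd y+o(1)\,.
\end{equation}
We define $k_\eps$ on $(a(T),a_0)$ symmetrically, and put $\Gamma=(a(T),a_0)\cup(b_0,b(T))$.

\subsection{Conclusion}
Take $g(K)=K$ in \eqref{eq:tip}. Then \eqref{eq:flux} and the energy inequality give
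\begin{equation}\label{eq:lower}
\lim_{\eps\downarrow0}\frac\pi8\int_\Gamma k_\eps^2\dd y=E(w_0)-E(w(T))+\int_0^T\big(\langle Lw,S\rangle-D(w)\big)\dd t\ge\frac\pi8K_c^2|\Gamma|\,.
\end{equation}
Next take $g(K)=(K-K_c)_+$. For a.e.~$t$ we have $K_b\le K_c$, so $g(K_b^\eps)\le|K_b^\eps-K_b|$. By \eqref{eq:M1} and the Cauchy--Schwarz inequality,
\[
\big|g(K_b^\eps)F_b^\eps\big|\le C\DD^{1/2}\Big(\int Z(w)^2e^{(x-b)/\eps}\dd x\Big)^{1/2}\,.
\]
The right hand side tends to zero and is bounded by $C\DD$. Therefore $\int_\Gamma(k_\eps-K_c)_+k_\eps\to0$, which implies $\int_\Gamma(k_\eps^2-K_c^2)_+\to0$. Together with \eqref{eq:lower}, this shows that $k_\eps^2\to K_c^2$ in $L^1(\Gamma)$. As $k_\eps\ge0$,
\begin{equation}\label{eq:kconv}
k_\eps\to K_c\quad\text{in }L^2(\Gamma)\,.
\end{equation}
In particular, \eqref{eq:lower} is an equality. Since $T$ is arbitrary, this proves (b).

Suppose that $b(t-)<b(t+)$ for some $t\in[0,T)$, where $b(0-)=b_0$. By continuity in $L^3$, $w(t)$ vanishes to the right of $b(t-)$. For $y\in(b(t-),b(t+))$ we have $t_y=t$, and hence $k_\eps(y)\to0$. This contradicts \eqref{eq:kconv}, so the tips are continuous. Now \eqref{eq:balance} shows that $E(w(t))$ is continuous. Since $w$ is weakly continuous in $H^{1/2}$ and strongly continuous in $L^2$, (a) follows.

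Finally, continuity of $b$ gives $k_\eps(y)=K_b^\eps(t_y)$, and the map $y\mapsto t_y$ carries the Lebesgue measure to $\mathrm db$. Thus \eqref{eq:kconv} is \eqref{eq:griffith2}. We have $\mathrm db\ge b'\dd t$, and $K_b^\eps\to K_b$ a.e. Fatou's lemma gives $(K_c-K_b)^2b'=0$ a.e., and likewise at $a$. This completes the proof of Theorem \ref{tm:griffith}.

\section{Derivation of reduced models --- proof of Theorem \ref{tm:limits}}\label{sec:limits}

\subsection{The sixth-order equation}
Put $u^H(x,t)=w^H(x,6t/H^3)$, $L^H=6H^{-3}L$ and $Z^H=6H^{-3}Z(u^H)$. Then
\[
\pa_tu^H=\pa_x\big((u^H)^{3/2}Z^H\big)+S_0\,.
\]
The symbol of $L^H$ converges to $\xi^4$ and is comparable to $\min\{\xi^4,H^{-3}|\xi|\}$. We multiply \eqref{eq:balance} by $6H^{-3}$ and use Gr\"onwall's inequality. In the new time variable we obtain
\begin{equation}\label{eq:thin}
\sup_{t\le T}\Big(\int\min\{\xi^4,H^{-3}|\xi|\}\,|\widehat{u^H}|^2\dd\xi+\ell^H\Big)+\int_0^T\|Z^H\|_{L^2}^2\dd t\le C\,,
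\end{equation}
with $C$ independent of $H$. The masses are bounded as well, and hence so is \eqref{eq:class}. As in Section \ref{sec:limit}, a subsequence converges in $C([0,T];L^3)$ for every $T$. By \eqref{eq:thin} the limit $u$ belongs to $L^\infty(0,T;H^2)$.

Fix a time at which all members of the sequence are admissible, and a subsequence on which $\|Z^H(t)\|_{L^2}$ is bounded. Then $\DD\le CH^{-6}$, and \eqref{eq:H1} gives $\|u^H(t)\|_{C^{1/2}}\le CH^{-6/5}$. Split $u^H(t)$ at frequency $1/H$. By \eqref{eq:thin} the low part is bounded in $H^2$, and the high part $u_\sharp$ satisfies $\|u_\sharp\|_{L^2}\le CH^2$. Hence
\[
\|u_\sharp\|_{L^\infty}\le C\|u_\sharp\|_{L^2}^{1/2}\|u_\sharp\|_{C^{1/2}}^{1/2}\le CH^{2/5}\,,
\]
and $u^H(t)\to u(t)$ uniformly. Since $L^Hu^H(t)\to\pa_x^4u(t)$ as distributions, it follows that $Z^H(t)\rightharpoonup Z^0(t)$ in $L^2(\{u(t)>0\})$, where $Z^0=\one_{\{u>0\}}u^{3/2}\pa_x^5u$. By Fatou's lemma $Z^0\in L^2(\R\times(0,T))$. The argument following \eqref{eq:cond} now gives \eqref{eq:sixth}.

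It remains to locate the support. For $\lambda>0$, integration by parts gives
\[
\int\frac{(\pa_xu)^4}{(u+\lambda)^2}\dd x=3\int\frac{(\pa_xu)^2\pa_x^2u}{u+\lambda}\dd x\,,\qquad\text{whence}\qquad\int_{\{u>0\}}\frac{(\pa_xu)^4}{u^2}\dd x\le9\|\pa_x^2u\|_{L^2}^2\,.
\]
Let $\beta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $0\le\zeta\in C_c^\infty(\R\setminus[a_0,b_0])$. Since $u\in L^2(0,T;H^1)$ and $\pa_tu\in L^2(0,T;H^{-1})$, we may test \eqref{eq:sixth} with $\zeta\lambda^{-1}\beta'(u/\lambda)$. This gives
\[
\int\zeta\beta(u(t)/\lambda)\dd x\le C\int_0^t\!\!\int_{\{\lambda<u<2\lambda\}}|Z^0|\big(u^{1/2}+u^{-1/2}|\pa_xu|\big)\dd x\dd t'\,.
\]
The right hand side tends to zero with $\lambda$, by dominated convergence. Thus $u(t)=0$ on $\{\zeta>0\}$, which proves (a).

\subsection{Propagation under injection}
Let $H=\infty$. Consider first an admissible triple with $D(w)=0$ and mass $M>0$. By Lemma \ref{lem:component} and its mirror image, no component of $\{w>0\}$ has an endpoint in $(a,b)$. So $w>0$ on $(a,b)$, and $\Lambda w$ is a constant $P$ there. By \eqref{eq:explicit} and uniqueness for the Dirichlet problem, $w=P\sqrt{((x-a)(b-x))_+}$. Consequently,
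\begin{equation}\label{eq:ellipse}
K_a=K_b=\frac{8M}{\pi\ell^{3/2}}\,,\qquad E(w)=e(M,\ell):=\frac{4M^2}{\pi\ell^2}\,,\qquad P=\pa_Me(M,\ell)\,.
\end{equation}

Fix $\nu$ and suppose that $\ell_\nu$ is bounded. By \eqref{eq:balance}, $E(w(t))+\int_0^tD(w)\le C(1+t)^2$. Choose admissible times $t_n\to\infty$ with $D(w(t_n))\le Ct_n$. The functions $w(t_n)/t_n$ are bounded in $H^{1/2}$, and their masses tend to $\nu Q$. Their dissipations and stress intensity factors tend to zero. Corollary \ref{cor:compact} then contradicts \eqref{eq:ellipse}. Hence $\ell_\nu(t)\to\infty$.

To prove \eqref{eq:law}, we pass to the slow time, in which the mass is $M(t)=M_0+Qt$. By \eqref{eq:balance}, the energy and the length are bounded on $[0,T]$ uniformly in $\nu$, and $\int_0^TD\dd t\le C\nu$. Every sequence $\nu\downarrow0$ thus has a subsequence on which $D\to0$ a.e.~and the tips converge at every time. Let $\ell$ be the limit length, $\ell_0=b_0-a_0$, and $\ell_c(t)=(8M(t)/(\pi K_c))^{2/3}$. By Corollary \ref{cor:compact}, for a.e.~$t$ the openings converge in $H^{1/2}$ to the profile \eqref{eq:ellipse}, and $\ell(t)\ge\ell_c(t)$. Passing to the limit in \eqref{eq:balance}, we find for a.e.~$t$
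\[
e(M(t),\ell(t))+G_c(\ell(t)-\ell_0)\le e(M_0,\ell_0)+\int_0^t\pa_Me(M,\ell)\,M'\dd t'\,.
\]
We apply \eqref{eq:graph} with $\ell$ in place of $b$. Since $\pa_\ell e=-G_c\ell_c^3/\ell^3$, the inequality becomes
\[
\int_{\ell_0}^{\ell(t)}\Big(1-\frac{\ell_c(t_y)^3}{y^3}\Big)\dd y\le0\,.
\]
The integrand is nonnegative, because $\ell_c\le\ell<y$ a.e.~before $t_y$, and $\ell_c(0)\le\ell_0$. Hence $y=\ell_c(t_y)\le\ell_c(t)$ for a.e.~$y\in(\ell_0,\ell(t))$. It follows that $\ell=\max\{\ell_0,\ell_c\}$ a.e. The lengths are monotone and this limit is continuous and independent of the subsequence. The convergence is therefore locally uniform, which completes the proof of Theorem \ref{tm:limits}.

\appendix

\section{Explicit formulas and Liouville theorems}

Let $l(x)=l_0+l_1x$. The function $l(x)\sqrt{(1-x^2)_+}$ is the imaginary part on $\R$ of
\[
l(\zeta)\sqrt{\zeta^2-1}-l_0\zeta-l_1\big(\zeta^2-\tfrac12\big)\,,
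\]
which is holomorphic in the upper half-plane and decays at infinity. The Cauchy--Riemann equations give
\begin{equation}\label{eq:explicit}
\Lambda\Big(l\sqrt{(1-x^2)_+}\Big)=l_0+2l_1x-\one_{\{|x|>1\}}\Big(\operatorname{sgn}(x)\,l(x)\sqrt{x^2-1}\Big)'\,.
\end{equation}

\begin{lemma}\label{lem:airfoil}
Let $w\in H^{1/2}(\R)$ be supported in $[a,b]$, with $g=\Lambda w\in L^\infty(a,b)$. Then $w=s+v$, where $s$ is given by \eqref{eq:s} and
\[
|K_a|+|K_b|+\|v\|_{W^{1,5/2}(\R)}\le C\|g\|_{L^\infty(a,b)}\,.
\]
The constant depends only on upper and lower bounds for $b-a$.
\end{lemma}

\begin{proof}
We may take $(a,b)=(-1,1)$. By the classical inversion formula for the airfoil equation \cite[Section 4.3]{Tri57}, $w$ is absolutely continuous, vanishes at $\pm1$, and
\begin{align*}
-\pi w'(x)&=\frac{1}{\sqrt{1-x^2}}\ \mathrm{p.v.}\!\int_{-1}^1\frac{\sqrt{1-y^2}\,g(y)}{x-y}\dd y\\
&=\sqrt{1-x^2}\ \mathrm{p.v.}\!\int_{-1}^1\frac{g(y)\dd y}{\sqrt{1-y^2}\,(x-y)}+\frac{1}{\sqrt{1-x^2}}\int_{-1}^1\frac{(x+y)g(y)}{\sqrt{1-y^2}}\dd y\,.
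\end{align*}
The Hilbert transform is bounded on $L^{5/2}$ with the $A_{5/2}$ weight $\min\{1,|1-x^2|\}^{5/4}$, see \cite{HMW73}. So the first term in the last line is bounded in $L^{5/2}$ by $C\|g\|_{L^\infty}$. For suitable $K_a$ and $K_b$, the second term differs from $-\pi s'$ by a bounded function, with the same bound.
\end{proof}

For a continuous function $V$ with
\begin{equation}\label{eq:growth}
|V(x)|\le C(1+|x|)^{9/10}\,,
\end{equation}
the distribution $\Lambda V$ is defined by $\langle\Lambda V,\varphi\rangle=\int V\Lambda\varphi$.

\begin{lemma}\label{lem:component}
Let $W\ge0$ be continuous and satisfy \eqref{eq:growth}. Let $(\alpha,\beta)$ be a bounded component of $\{W>0\}$ on which $\pa_x\Lambda W=0$, and let $W=O(|x-\beta|^{3/5})$ near $\beta$. Then neither of the following can hold:
\begin{enumerate}[(i)]
\item $W=O(|x-\alpha|^{3/5})$ near $\alpha$;
\item $W=0$ on $(-\infty,\alpha]$.
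\end{enumerate}
\end{lemma}

\begin{proof}
We may take $(\alpha,\beta)=(-1,1)$. Let $\varphi=l\sqrt{(1-x^2)_+}$, with $l=x$ in case (i) and $l=1+x$ in case (ii). By \eqref{eq:explicit}, $\pa_x\Lambda\varphi=2$ on $(-1,1)$. For $|x|>1$,
\[
\pa_x\Lambda\varphi(x)=\frac2\pi\int_{-1}^1\frac{\varphi(y)}{(x-y)^3}\dd y\,.
\]
This is positive for $|x|>1$ in case (i), as one sees by pairing $y$ with $-y$. It is positive for $x>1$ in case (ii). In both cases $\int W\pa_x\Lambda\varphi\dd x>0$, where the integral is taken over $\R\setminus\{\pm1\}$.

Now decompose $\varphi$ by a smooth partition of unity which is dyadic towards $\pm1$. Each piece $\varphi_k$ belongs to $C_c^\infty(-1,1)$, so $\int W\pa_x\Lambda\varphi_k=0$. If $\varphi_k$ is supported at distance about $2^{-k}$ from an endpoint, and $d$ denotes the distance to that endpoint, then
\[
|\pa_x\Lambda\varphi_k|\le C2^{3k/2}(1+2^kd)^{-3}\,.
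\]
At an endpoint where $W=O(d^{3/5})$, this gives $\int W|\pa_x\Lambda\varphi_k|\le C2^{-k/10}$. At the endpoint $-1$ in case (ii), the vanishing of $l$ provides an additional factor $2^{-k}$, and the integral is at most $C2^{-k/2}$. The series therefore converges absolutely, and $\int W\pa_x\Lambda\varphi=0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:liouville}
Let $V\in C^{3/5}_{\rm loc}(\R)$ satisfy \eqref{eq:growth}. Then $V$ is constant in each of the following cases:
\begin{enumerate}[(a)]
\item $\pa_x\Lambda V=0$ on $\R$;
\item $V=0$ on $(-\infty,0]$ and $\pa_x\Lambda V=0$ on $(0,\infty)$;
\item $V\ge0$ and $\pa_x\Lambda V=0$ on $\{V>0\}$;
\item $V=0$ on $(-\infty,0]$, $W=V+\kappa\sqrt{x_+}\ge0$ for some $\kappa>0$, and $\pa_x\Lambda V=0$ on $\{W>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) the Fourier transform of $V$ is supported at the origin. So $V$ is a polynomial, and it is constant by \eqref{eq:growth}.

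Suppose next that $\Lambda V$ equals a constant $P$ on $(0,\infty)$. Let $U(x,y)$ be the Poisson extension of $V$, continued evenly in $y$. It is continuous and has the growth \eqref{eq:growth}. The function $U+P|y|$ is harmonic in $\mathbb C\setminus(-\infty,0]$. Blowing down, we find that $P|y|$ is harmonic there, so $P=0$. Thus $\tilde U(\zeta)=U(\zeta^2)$ is harmonic for $\operatorname{Re}\zeta>0$, continuous up to the boundary, and $O(|\zeta|^{9/5})$ at infinity.

In case (b), $\tilde U$ vanishes on the imaginary axis. By odd reflection and Liouville's theorem, $\tilde U=c\operatorname{Re}\zeta$. Then $V=c\sqrt{x_+}$, and $c=0$ because $V\in C^{3/5}_{\rm loc}$.

In case (c), Lemma \ref{lem:component} excludes bounded components of $\{V>0\}$. If a component is a half-line, we may take it to be $(0,\infty)$. Then $\tilde U>0$ in the half-plane and $\tilde U(0)=0$. Hopf's lemma gives $V(x)\ge c\sqrt x$ for small $x>0$, which is again impossible. So $\{V>0\}$ is empty or equal to $\R$, and (a) applies.

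In case (d), $\{W>0\}$ has a component $(0,\beta)$. On it $\pa_x\Lambda W=0$, since $\Lambda\sqrt{x_+}=0$ on $(0,\infty)$. Lemma \ref{lem:component} excludes $\beta<\infty$, and therefore (b) applies.
\end{proof}

\end{document}
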